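# An unconditional derivation of the Boltzmann equation from quantum many-body dynamics in the weak-coupling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Holmer derived the Boltzmann equation from weakly coupled quantum $N$-body dynamics, assuming that the evolved Wigner marginals stay nonnegative and satisfy regularity bounds uniformly in $N$. For smooth factorized initial states we remove both assumptions. We prove propagation of chaos and convergence to the nonlinear, spatially inhomogeneous Boltzmann equation on a kinetic time interval. If the coupling constant is small, the result holds for all kinetic times.

## 1. The result

Let $N=\varepsilon^{-3}$ and fix $g>0$. Let the density matrix $\Gamma_N$ solve $i\varepsilon\partial_t\Gamma_N=[\mathsf H_N,\Gamma_N]$ on $L^2(\mathbb R^{3N})$, where
$$\mathsf H_N=-\frac{\varepsilon^2}{2}\sum_j\Delta_{y_j}+g\sqrt\varepsilon\sum_{i<j}\phi\Big(\frac{y_i-y_j}{\varepsilon}\Big).$$
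Write $\hat f(\eta,\xi)=\int e^{i(\eta\cdot y+\xi\cdot v)}f\,dy\,dv$. The Wigner marginals $f_N^{(k)}$ are defined by
$$\hat f_N^{(k)}(t,\eta,\xi)=\operatorname{Tr}\,\Gamma_N(t)\exp\Big(i\sum_{j\le k}(\eta_j\cdot y_j-i\varepsilon\,\xi_j\cdot\nabla_{y_j})\Big).$$
The expected limit equation is
$$(\partial_t+v\cdot\nabla_y)f=Q(f,f),\tag{1}$$
$$Q(f,f)=\frac{g^2}{8\pi^2}\int_{\mathbb R^3\times S^2}|\omega\cdot(v-u)|\,\big|\hat\phi\big((\omega\cdot(v-u))\omega\big)\big|^2\,[f(v^*)f(u^*)-f(v)f(u)]\,du\,d\omega,$$
with $v^*=v-(\omega\cdot(v-u))\omega$ and $u^*=u+v-v^*$.

**Theorem 1.** *Let $\phi$ be a real, even Schwartz function with $\int\phi=0$. Let $\Gamma_N(0)=\gamma_N^{\otimes N}$, where the Wigner functions $f_{0,N}$ of the one-particle density matrices $\gamma_N$ converge to $f_0$ in Schwartz space. There is $c_*>0$, depending only on $\phi$ and on the Schwartz bounds of the $f_{0,N}$, such that the following holds whenever*
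$$g^2\min(T,1)\le c_*.$$

1. *Equation (1) has a unique mild solution $f\in C([0,T];L^1)\cap L^\infty_{t,y}L^1_v$ with datum $f_0$. It is a probability density.*
2. *For every $k$, $\hat f_N^{(k)}(t)\to\hat f(t)^{\otimes k}$ pointwise, uniformly for $t\in[0,T]$. Hence $f_N^{(k)}(t)\to f(t)^{\otimes k}$ as tempered distributions.*

For $g=1$ this gives a positive kinetic time. For $g^2\le c_*$ it gives every $T<\infty$. Every Schwartz probability density $f_0$ is allowed: take $\gamma_N$ to be the mixture of Gaussian coherent states with weight $f_0$.

### Previous results

- Chen and Holmer [1, Theorem 1.1] treat this model for radial $\phi$. They assume (i) asymptotic chaos at time zero, (ii) $f_N^{(k)}\ge0$ on $[0,T]$, and (iii) a "cycle regularity" condition on $[0,T]$, uniformly in $N$. They do not derive (ii) or (iii) from the initial data. The earlier derivations [2, 5] also assume properties of the evolved state.
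- For factorized data, Benedetto, Castella, Esposito and Pulvirenti summed a subseries of the perturbation expansion [3]. They then proved term-by-term convergence of the full expansion when $\int\phi=0$ [4]. This does not control its sum.
- Madsen, Nam, Spohn and Tran [6], following Lukkarinen and Spohn [7], reach the kinetic time for the *equilibrium* two-point time correlation of lattice fermions in dimension at least four. Results such as [8] concern other scalings. See [9] for a recent account.

**What is new.** Theorem 1 assumes nothing at positive times. To my knowledge it is the first unconditional derivation of (1) from this dynamics. It is the analogue of the classical theorems of Lanford and of Illner–Pulvirenti.

In exchange for dropping (ii) and (iii), we take smooth product data and restrict $g^2\min(T,1)$. Asymptotic chaos alone cannot suffice: reversing the velocities at time $T$ gives asymptotically chaotic data whose limit solves (1) with $-Q$. Our convergence becomes the weak $L^2$ convergence of [1] whenever the marginals are bounded in $L^2$, as is assumed there. Product states obey Maxwell–Boltzmann statistics, as in [3, 4]. We do not treat Bose or Fermi statistics.

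**Method.** Section 3 bounds the sum of all connected diagrams up to order $(\log N)^{11}$. The aim of gaining a power proportional to the distance from the leading diagrams comes from Deng and Hani [10]. Time-ordered spanning trees are used in [7], and stationary phase in [4].

Section 4 shows that this finite-order information controls the true dynamics. We use the exponential ansatz of coupled-cluster theory in the Bargmann representation. We cut off large fields along a Föllmer process, whose drift is given by a truncated Polchinski equation. See [11, 12] for these tools.

## 2. Diagrams

Put $L=\log N$, $\lambda=g\sqrt\varepsilon$, $\tau=T/\varepsilon$ and $T_*=\min(T,1)$. Constants $C,c$ do not depend on $g,T,N$. We take $N$ large depending on $g$ and $T$.

Until Section 5 we use microscopic units: $x=y/\varepsilon$, $\hat p=-i\nabla_x$, and times in $[0,\tau]$. The Weyl operators $W(k,\xi)=e^{i(k\cdot x+\xi\cdot\hat p)}$ satisfy
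$$W(k,\xi)W(k',\xi')=e^{\frac i2(\xi\cdot k'-k\cdot\xi')}W(k+k',\xi+\xi').\tag{2}$$
In the interaction picture the pair interaction is
$$V_{ij}(t)=\lambda(2\pi)^{-3}\int\hat\phi(k)\,W_i(k,tk)\,W_j(-k,-tk)\,dk.$$

Choose $\psi\in\mathfrak h=L^2(\mathbb R^3)\otimes\ell^2$ with $\operatorname{Tr}_{\ell^2}|\psi\rangle\langle\psi|=N\gamma_N$. In the symmetric Fock space over $\mathfrak h$, let $\Psi(t)$ be the evolution under $\sum_{i<j}V_{ij}(t)$ of
$$\Psi(0)=e^{-N/2}\bigoplus_m\psi^{\otimes m}/\sqrt{m!}.$$
Its $m$-particle component describes the evolution of $\gamma_N^{\otimes m}$, with a Poisson weight. For an operator $\mathcal O$ on $\mathfrak h^{\otimes j}$, let $\mathcal E_t(\mathcal O)$ be the expectation in $\Psi(t)$ of $\sum\mathcal O_{i_1\dots i_j}$, summed over distinct indices.

A *diagram* $G$ consists of:

- $n$ labelled edges, each with two labelled ends and a sign, *ket* or *bra*;
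- a partition of the $2n$ ends into *particles*, with the two ends of each edge in different particles.

Thus $G$ is a loopless multigraph whose vertex set $\mathcal V$ is the set of particles. Its weight is $w(G)=1/(2^nn!)$ and its amplitude is
$$A_t(G)=\int_{[0,t]^n}\Big\langle\psi^{\otimes\mathcal V},\prod_e\big(\mp iV_e(t_e)\big)\psi^{\otimes\mathcal V}\Big\rangle\prod_e dt_e.$$
The operators act in *contour order*: first the ket edges (sign $-$) by increasing time, then the bra edges (sign $+$) by decreasing time.

A diagram may also have one or two *marked* particles, possibly without ends. Prescribed Weyl operators act on them between the kets and the bras.

Replace $V$ by $\zeta V$. The Dyson series shows that the formal Taylor series of $\mathcal E_t(O)$, or of $\mathcal E_t(O'\otimes O)$, is $\sum\zeta^nw(G)A_t(G)$ over diagrams with one, or two, marks. Amplitudes factorize over connected components. The unmarked components sum to $\|\Psi\|^2=1$, so they may be omitted.

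A *doubled tree* is a tree with every edge replaced by two parallel edges.

**Proposition 2.** *Let $g^2T_*$ be small enough, $t\le\tau$ and $1\le n\le L^{11}$. Then*
$$\sum_Gw(G)|A_t(G)|\le N\,128^{-n},$$
*where the sum is over connected diagrams with $n$ edges and at most two marks. If a fixed connected $G$ is not a doubled tree, then $A_t(G)/N\to0$. Both statements are uniform in $t$ and in the Weyl operators.*

Call a quantity *negligible* if it is $O(e^{-cL^2})$ uniformly in $t\le\tau$.

**Proposition 3.** *Under the same condition, let $j\le2$ and $\|\mathcal O\|\le1$. Then $\mathcal E_t(\mathcal O)$ differs negligibly from its Taylor polynomial of degree $n_0=\lceil L^2\rceil$ evaluated at $\zeta=1$.*

## 3. Proof of Proposition 2

Fix a connected $G$. For an edge set $I$, let $\operatorname{rk}I$ be the size of a spanning forest, and put $\sigma(I)=|I|-2\operatorname{rk}I$.

### 3.1 The core

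Repeatedly delete a vertex of degree two if either

- (a) both its edges go to the same vertex, or
- (b) another vertex of degree two has the same two distinct neighbours.

These moves preserve connectedness and $\sigma$. Let $G_1$ be the final graph. If it is a single vertex, then $G$ is a doubled tree.

A *chain vertex* of $G_1$ has degree four and is joined by double edges to two distinct vertices. If all vertices are of this kind, declare one of them not to be a chain vertex. A *chain* is a maximal path of at least two chain vertices, together with the incident edges.

Let $r$ be the number of edges of $G_1$ that meet a non-chain vertex. Deleting the chains leaves the *core* $H$. It has $m\le r$ edges, and there are at most $r$ chains.

Choose a minimal set of chains that connects $H$. Call the remaining $\ell$ chains *closing*. Then
$$\sigma(G)=\sigma(H)+2\ell.\tag{3}$$

The total weight of the connected diagrams with given $n$ and $r$ is at most
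$$C^n(2n)^{Cr}.\tag{4}$$
Indeed, each isomorphism class has total weight at most one, and the signs and marks cost $C^n$. The core, the chain endpoints and the chain lengths determine $G_1$, at cost $(2n)^{Cr}$.

To recover $G$, give each deleted vertex its type and a parent: its neighbour in (a), its twin in (b). There are at most $C^n$ such forests. Also record, for each non-chain vertex of $G_1$, its neighbours at the stage when it has degree two, if there is one. This costs $(2n)^{Cr}$, and these data determine $G$.

### 3.2 Reduction to a determinant

Fix $I\subset E(H)$, oriented and totally ordered. Let $\mathcal Z$ be the space of pairs $(v,k)$, where $v_j\in\mathbb R$ for each particle and $k$ is a real circulation on $I$. Give it the squared norm $\sum v_j^2+\sum k_e^2$.

List the ends of $I$ at particle $j$ in order. They have momenta $q_a=\pm k_e$ and times $t_a=t_e$. Put $P_a=v_j+q_1+\dots+q_a$. For $\mathbf t=(t_e)_{e\in I}$ define
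$$M_{\mathbf t}(v,k)=\sum_j\sum_at_a(P_a^2-P_{a-1}^2),\qquad D(\mathbf t)=|\det(1-iM_{\mathbf t})|,$$
$$J(I)=\sum_{\text{orders of }I}\int_{[0,\tau]^I}D^{-3/2}\,d\mathbf t,\qquad J(\emptyset)=1.$$

**Lemma 4.** *For every $I\subset E(H)$,*
$$|A_t(G)|\le N(Cg\sqrt{T_*})^n(1+T)^{4r}\,\mathcal G(I),\qquad\mathcal G(I)=\tau^{\sigma(H)/2-\sigma(I)-\ell}\,\tau^{-\operatorname{rk}I}J(I).$$

*Proof.* By (2), a particle that receives the momenta $q_a\in\mathbb R^3$ at times $t_a$, in contour order, contributes
$$N\exp\Big(\frac i2\sum_{a<b}(t_b-t_a)q_a\cdot q_b\Big)\,\hat f_{0,N}\Big(\eta_j,\sum_at_aq_a\Big),\qquad\varepsilon\eta_j=\sum_aq_a.\tag{5}$$
A mark shifts both arguments and adds a phase linear in $q$. All bounds below are uniform under these changes.

The inversion formula for the Gaussian short-time Fourier transform gives
$$\hat f_{0,N}(\eta,\xi)=\int c(\eta,a,b)\,e^{-|v-a|^2/2+i(b+\xi)\cdot v}\,dv\,da\,db.$$
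Here $|c|\le c_0(\eta)c_1(a,b)$, with $c_0,c_1$ bounded, integrable and independent of $N$. On each edge of $I$, write $\hat\phi$ likewise as an integrable superposition of the functions $e^{-|k-a|^2/2+ib\cdot k}$. At cost $C^n$ we may fix all the parameters $a,b$.

*Variables.* Call the components of $(\mathcal V,I)$ *nodes*, and the edges outside $I$ *external*. Order the nodes so that each one after the first is joined to an earlier one, as follows. First explore $H$ and the connecting chains. Then traverse each closing chain. Finally restore the deleted vertices in reverse order.

Each vertex outside $H$ is then reached by two *entry edges* from earlier nodes. The last double edge of a closing chain is not an entry pair.

Take a spanning tree consisting of a spanning forest of $I$ and, for each node after the first, one edge to an earlier node. For a vertex outside $H$ use an entry edge. The number of external non-tree edges is
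$$\nu=n-|I|-\operatorname{rk}G+\operatorname{rk}I.$$
Replace the tree momenta by the variables $\eta_j$, omitting one particle of the first node. The Jacobian turns $N^{|\mathcal V|}$ into $N$. The non-tree momenta of $I$ parametrize circulations on $I$, and they do not affect the external momenta.

*Gaussian integration.* Integrate over these circulations and over all $v_j$. In each of the three coordinates the quadratic part of the phase is $M_{\mathbf t}/2$. For real symmetric $M$,
$$\Big|\int_{\mathbb R^d}e^{-|z-a|^2/2+iz\cdot Mz/2+ib\cdot z}\,dz\Big|\le(2\pi)^{d/2}|\det(1-iM)|^{-1/2}.$$
A common shift of the $v_j$ in a node $\mathcal C$ lies in the kernel of $M_{\mathbf t}$, and we integrate these directions exactly. The measure in non-tree coordinates is at most the Euclidean measure on circulations. We obtain the bound
$$C^nD^{-3/2}\prod_{\mathcal C}\exp\big(-|\Xi_{\mathcal C}+b_{\mathcal C}|^2/2|\mathcal C|\big).$$
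Here $b_{\mathcal C}$ is constant, and $\Xi_{\mathcal C}=\sum t_aq_a$ is summed over the external ends in $\mathcal C$. The times of $I$ occur only in $D$ and contribute at most $J(I)$.

*External times.* Drop the factor of the first node and integrate the others in increasing order. The times used for a node do not occur in the factor of any later node.

For a node in $H$, use the time of its tree edge $e$. This gives $C|\mathcal C|^{1/2}/|k_e|$. The denominator is absorbed by $|\hat\phi(k_e)|\le C|k_e|$, and $\prod|\mathcal C|\le C^n$.

For a vertex $j$ outside $H$, use the times of both entry edges $e,e'$, where $e$ is the tree edge. This gives
$$C\min\big(\tau/|k_e|,\ 1/|k_e\times k_{e'}|\big).$$
Each remaining external time gives $\tau$.

*External momenta.* Orient the entry edges towards $j$ and put $K_j=k_e+k_{e'}$. Then
$$\int|\hat\phi(K_j-k)\hat\phi(k)|\min\Big(\frac{\tau}{|K_j-k|},\frac1{|K_j\times k|}\Big)dk\le C\min(\tau,|K_j|^{-1}).\tag{6}$$
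A tree momentum is determined by the $\eta$'s in the subtree below it and by the non-tree edges leaving that subtree. So $(k_{e'},\eta_j)$ does not occur in the factor of a later vertex. Also $K_j-\varepsilon\eta_j$ is independent of this pair.

Integrate these pairs in increasing order. By (6) and the weight $c_0(\eta_j)$, each gives $C\min(\tau,\varepsilon^{-1})=C\tau T_*/T$.

We treat the last two vertices of a closing chain differently. Let $k_*$ be the momentum of one edge of its last double edge. Both $K_j$ have the form $\pm k_*+\text{const}$, and no later factor involves $k_*$. Apply (6) to both vertices and then use
$$\sup_{a,a'}\int\frac{|\hat\phi(k_*)|\,dk_*}{|k_*-a|\,|k_*-a'|}<\infty.$$
These two vertices give $C$ instead of $\tau^2$. All remaining variables have integrable weights.

At least $n/2-4r$ vertices outside $H$ give the factor $T_*/T$. Hence
$$|A_t(G)|\le N(C\lambda)^nJ(I)\,\tau^{\nu-2\ell}(T_*/T)^{n/2-4r}.$$
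By (3), $\nu-2\ell=n/2+\sigma(H)/2-\sigma(I)-\ell-\operatorname{rk}I$. Finally $\lambda^2\tau=g^2T$. ∎

**Lemma 5.** *For every order of $I$, $\int_{[0,\tau]^I}D^{-5/4}\,d\mathbf t\le C^{|I|}\tau^{\operatorname{rk}I}$.*

*Proof.* Choose a spanning forest greedily, from the last edge to the first. The fundamental cycle of a non-forest edge $e$ then uses only $e$ and later edges.

Restrict $M_{\mathbf t}$ to $v=0$. This does not increase its singular values. In the basis of fundamental cycles, the Gram matrix $\mathsf G$ satisfies $\mathsf G\ge1$. By the matrix-tree theorem, $\det\mathsf G\le2^{|I|}$. So $D\ge2^{-|I|}|\det(\mathsf G-iM_{\mathbf t})|$.

Consider the principal submatrix indexed by $e$ and the later non-forest edges. It contains no time of an edge before $e$. The time $t_e$ occurs only as the term $-2it_e$ in the $(e,e)$ entry. Successive Schur complements therefore give
$$\det(\mathsf G-iM_{\mathbf t})=\prod_{e\text{ non-forest}}(w_e-2it_e),$$
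where $w_e$ depends only on the times of later edges. Moreover $\operatorname{Re}w_e\ge1$, since taking Schur complements preserves the property that the Hermitian part is at least $1$.

Integrate the non-forest times from first to last. Each integral is bounded by a constant. Each forest time gives $\tau$. ∎

Since $D\ge1$, it follows that
$$\mathcal G(I)\le C^rr!\,\tau^{\sigma(H)/2-\sigma(I)-\ell}.\tag{7}$$
The exponent $5/4$ is smaller than $3/2$, so there is a further gain wherever $D$ is large. We now study the set where $D$ is small.

### 3.3 A dimension count

Take $I=E(H)$ with a fixed order. Along each particle, join consecutive ends by a *line* carrying $P_a$. Join the last end to the first by a *return line* carrying $v_j$.

These $2m$ lines form a 4-regular graph $\mathcal F$ with vertex set $E(H)$. Ignoring isolated particles, $\mathcal Z$ is the cycle space of $\mathcal F$, and
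$$M_{\mathbf t}=\sum_{\text{lines }l}(t_{\mathrm{start}(l)}-t_{\mathrm{end}(l)})P_l^2,\qquad\|(v,k)\|^2\le3\sum_lP_l^2.\tag{8}$$

For a set $X$ of lines, let $\mathcal N_X\subset\mathbb R^m$ be the space of $\mathbf t$ for which $M_{\mathbf t}$ vanishes on the cycle space of $\mathcal F\setminus X$.

Call $X$ *admissible* if it contains the return line of every particle it meets. Cutting at $X$ then splits these particles into $|X|$ intervals of ends. Regard each interval as a *special* vertex, and call the unsplit particles *ordinary*. This gives a graph $H_X$ with the same edges as $H$. Let $b_X$ be its number of bridges.

**Lemma 6.** *There are absolute constants $c_2\in(0,1)$ and $C_2\ge1$ such that, for $r\ge1$ and admissible $X$,*
$$\dim\mathcal N_X\le m/2-c_2r+C_2(|X|+\ell+b_X).$$

*Proof.* A flow on $\mathcal F\setminus X$ consists of a circulation on $H_X$ and an arbitrary $v_j$ at each ordinary vertex. Test $M_{\mathbf t}$ on the unit circulation around a cycle of $H_X$. For $\mathbf t\in\mathcal N_X$ we get two kinds of relations.

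- **(R1)** At an ordinary vertex of the cycle, its two edges have equal times.
- **(R2)** The sum of $t_{\rm first}-t_{\rm second}$ over the special vertices of the cycle is zero. Here "first" and "second" refer to the order of the two cycle edges at the vertex.

Decompose $H_X$ into blocks. Relate two edges if they lie in the same block and share an ordinary vertex. Call the classes of the generated equivalence relation *pieces*. Two edges of a block lie on a common cycle, so (R1) makes $\mathbf t$ constant on each piece.

Each piece is of one of five kinds:

- a bridge;
- a double edge forming a whole block, which we call *regular*;
- a *1-link*: a non-bridge edge between special vertices;
- a *2-link*: a path of length two between distinct special vertices, with an ordinary middle vertex;
- a *large* piece, with at least three edges.

Let $m_1$ and $m_2$ count the 1-links and 2-links. Let $m_2'$ count the distinct endpoint pairs of 2-links. Let $m_3$ count the edges in large pieces. The number of pieces is at most
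$$m/2+b_X/2+m_1/2-m_3/6.\tag{9}$$

*The rank of (R2).* In a cycle of 1-links, the first edge has coefficient $2$ in (R2). Delete that edge and repeat. The resulting relations are triangular, so the rank is at least $m_1-|X|$.

Next keep one 2-link for each endpoint pair. They form a simple graph on $|X|$ vertices. Its cycles give cycles of $H_X$, because 2-links with a common middle vertex lie in different blocks.

Mader's theorem [13] says that a simple graph with more than $C$ edges per vertex contains a subdivision of $K_{2,3}$. In such a subdivision, let $e_1<e_2<e_3$ be the links at a vertex of degree three, in their order there. The coefficients of $t_{e_2}$ in (R2), for the cycles through $e_1,e_2$ and through $e_2,e_3$, differ by $2$. So one of them is nonzero. Delete $e_2$ and repeat. The rank is therefore also at least $m_2'-C|X|$.

Combine the two rank bounds with weights $3/4$ and $1/4$. By (9),
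$$\dim\mathcal N_X\le\frac m2-\frac\Sigma6+C(|X|+\ell+b_X),\qquad\Sigma=|X|+\ell+b_X+m_1+m_2'+m_3.$$

*It remains to prove $r\le C\Sigma$.* If $\Sigma=0$, then $G_1$ is a nontrivial doubled tree and move (a) applies, which is impossible. So $\Sigma\ge1$.

Put the chains back into $H_X$, omitting the last double edge of each closing chain. Attach a chain that ends at a split particle to any of its copies. The new graph has at most $|X|+1$ components, and we root each of them.

Its blocks are those of $H_X$ and the double edges of the chains. Call the latter regular too. There are at most $\Sigma$ irregular blocks, because 2-links in different blocks have different endpoint pairs. The regular blocks are the edges of a rooted forest $\mathcal R$ on the whole vertex set.

Call a vertex *exceptional* if it is one of the following:

- a chosen root, a special vertex, or the $\mathcal R$-parent of a special vertex;
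- an endpoint of a bridge, of an edge in a large piece, or of an omitted edge;
- the top of an irregular block, that is, its vertex nearest the root.

There are $O(\Sigma)$ exceptional vertices. Any other vertex has exactly two edges in the block above it, and these form a regular block or a 2-link. Its remaining edges go to its $\mathcal R$-children.

If such a vertex has no children, it has degree two in $G_1$. Since (a) and (b) do not apply, it is the middle of a 2-link, and there is at most one such vertex for each endpoint pair. So $\mathcal R$ has $O(\Sigma)$ childless vertices.

Consequently only $O(\Sigma)$ vertices are exceptional, have no $\mathcal R$-parent, or fail to have exactly one child. Their total $\mathcal R$-degree is $O(\Sigma)$. Every other vertex is a chain vertex of $G_1$.

Finally, the middle of a 2-link either is the top of its block, or has that block above it and hence no $\mathcal R$-parent. So $m_2=O(\Sigma)$. Counting the edges at non-chain vertices now gives $r=O(\Sigma)$. ∎

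### 3.4 The gain

Set $\delta=c_2/(20C_2)$ and $\kappa=c_2/4$. For $r\ge1$ put
$$\Lambda=C_\delta\log(2r),\qquad\rho=\frac{\kappa\delta r}{16\Lambda},$$
where $C_\delta$ is large. Call a cycle of $\mathcal F$ *short* if it has at most $\Lambda$ lines.

**Lemma 7.** *If $1\le r\le L^{11}$, then $\mathcal G(I)\le C^rr!\,\tau^{-\rho/8}$ for some $I\subset E(H)$.*

*Proof. Case 1: $|\sigma(H)|/2+\ell\ge\rho/8$.* Use (7) with $I=\emptyset$ or $I=E(H)$. From now on assume that Case 1 fails.

*Case 2: for some order there is an admissible $X$ with $|X|\le\delta r$ and $b_X\ge3\delta r$.* Let $I$ be $E(H)$ minus the bridges of $H_X$. Removing these bridges creates $b_X$ new components. Regluing the special vertices reduces the number of components by at most $|X|$. So
$$\sigma(I)\ge\sigma(H)+b_X-2|X|\ge\sigma(H)+\delta r,$$
and (7) suffices.

*Case 3: neither case holds.* Take $I=E(H)$, so that $\mathcal G(I)\le\tau^{-m/2}J(I)$. Fix an order. By Lemma 5,
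$$\int_{D>\tau^\rho}D^{-3/2}\le C^m\tau^{\operatorname{rk}H-\rho/4}\le C^m\tau^{m/2-\rho/8}.$$

Suppose instead that $D(\mathbf t)\le\tau^\rho$. As long as there are short cycles $c,c'$, possibly equal, with $|M_{\mathbf t}(c,c')|>\tau^\kappa$, delete their lines. Suppose this takes $h$ steps.

Pairs from different steps have disjoint lines, so by (8) the matrix $M_{\mathbf t}(c_i,c_j')$ is diagonal. By the norm bound in (8), $M_{\mathbf t}$ has $h$ singular values of size at least $\tau^\kappa/(3\Lambda)\ge\tau^{\kappa/2}$. Hence $h\le2\rho/\kappa$, and at most $\delta r/4$ lines were deleted.

Now apply the standard ball-growing argument to the remaining graph. Grow a ball until the number of lines leaving it is at most $\delta/8$ times the number inside. Delete the leaving lines and repeat on the rest. This deletes at most $\delta r/4$ further lines. While a ball grows, its number of lines increases geometrically, so each radius is at most $(\Lambda-1)/2$.

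We have found $X_0$ with $|X_0|\le\delta r/2$ and two properties:

- short cycles span the cycle space of $\mathcal F\setminus X_0$;
- $|M_{\mathbf t}(c,c')|\le\tau^\kappa$ for all short cycles $c,c'$ of $\mathcal F\setminus X_0$.

Adding return lines gives an admissible $X\supset X_0$ with $|X|\le\delta r$. By Lemma 6,
$$\dim\mathcal N_{X_0}\le\dim\mathcal N_X\le m/2-3c_2r/4.$$

For fixed $X_0$, the linear forms $\mathbf t\mapsto M_{\mathbf t}(c,c')$ have integer coefficients and common kernel $\mathcal N_{X_0}$. A nonzero integer minor has modulus at least one. So the set where all these forms are bounded by $\tau^\kappa$ has volume at most $(2\tau^\kappa)^m\tau^{\dim\mathcal N_{X_0}}$ in $[0,\tau]^m$.

There are at most $4^m$ sets $X_0$. Hence
$$|\{D\le\tau^\rho\}|\le8^m\tau^{m/2-c_2r/2}.$$
Sum over the $m!$ orders. ∎

Lemmas 4 and 7 give
$$|A_t(G)|\le N(Cg\sqrt{T_*})^n\big[n(1+T)^4\,\tau^{-c/\log(2n)}\big]^r.$$
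For $r=0$ this is Lemma 4 with $I=\emptyset$. It proves the second claim of Proposition 2.

If $n\le L^{11}$, then $\tau^{-c/\log(2n)}\le e^{-c'L/\log L}$, which is smaller than any negative power of $L$. So after multiplying by (4), the sum over $r$ is at most $2N(Cg\sqrt{T_*})^n$. This proves Proposition 2. ∎

## 4. Proof of Proposition 3

### 4.1 The Bargmann representation

Take finite-rank projections on $\mathfrak h$ that fix $\psi$ and converge strongly to the identity. Compress $V(t)$ and $\mathcal O$ by them. At fixed $N$, the expectations and the finitely many relevant amplitudes converge uniformly in $t$, by dominated convergence in the Dyson integrals.

We may therefore assume that $\mathfrak h=\mathbb C^d$ and that Proposition 2 holds with $64$ in place of $128$. All bounds below are independent of $d$. Tensors carry their Euclidean norms, and a dot denotes bilinear contraction.

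Identify Fock space with the entire functions in $L^2(\mu)$, where $d\mu=\pi^{-d}e^{-|z|^2}dz$. Then
$$i\dot\Psi=\tfrac12z^{\otimes2}\cdot V\partial^2\Psi,\qquad\|\partial^j\Psi\|^2=N^j,\qquad\mathcal E_t(\mathcal O)=\langle\partial^j\Psi,\mathcal O\,\partial^j\Psi\rangle.$$
On all of $L^2(\mu)$, the adjoint of $\partial_\alpha$ is $z_\alpha-\bar\partial_\alpha$.

As a formal series, $\Psi=\exp\sum_{a\ge0}\zeta^aS_a$. Here $S_0=z\cdot\psi-N/2$, and the $S_a$ are polynomials satisfying
$$i\dot S_{a+1}=\tfrac12z^{\otimes2}\cdot V\Big(\partial^2S_a+\sum_{b+c=a}\partial S_b\otimes\partial S_c\Big).$$
Hence $\Phi=\exp\sum_{a\le n_0}S_a$ satisfies
$$i\dot\Phi=\tfrac12z^{\otimes2}\cdot V(\partial^2\Phi-R\Phi),\qquad R=\partial^2S_{n_0}+\sum_{b,c\le n_0\le b+c}\partial S_b\otimes\partial S_c.\tag{10}$$
The function $\Phi$ need not lie in $L^2(\mu)$, so we must cut it off.

### 4.2 An auxiliary diffusion

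Fix $t$. For an unmarked diagram define a polynomial $G(z)$ by modifying $A_t(G)$ as follows. For each particle with only ket ends, contract with $z$ instead of $\bar\psi$. For each particle with only bra ends, contract with $\bar z$ instead of $\psi$. Call the other particles *mixed*. Thus $G(\bar\psi)=A_t(G)$.

For $0\le s\le1$ and $a\ge1$ put
$$U_a(s,z)=\sum_{G\text{ connected},\ a\text{ edges}}w(G)\,(1-s)^{\#\{\text{mixed particles}\}}\,G(z).$$

Let $B_s$ be complex Brownian motion with $\mathbb E\,B_s^\alpha\bar B_s^{\alpha'}=s\,\delta_{\alpha\alpha'}$. The series $\Psi/\Psi(0)$ is the sum of $\zeta^nw(G)G(z)$ over diagrams with only ket edges. A Wick contraction joins a ket particle and a bra particle into a mixed one. Therefore, as formal series,
$$\exp\sum_a\zeta^aU_a(s,z)=\mathbb E\,\big|\Psi/\Psi(0)\big|^2(z+B_{1-s}).\tag{11}$$
So $U_a$ is real and $U_a(1,\cdot)=2\operatorname{Re}S_a$. The measure $|\Psi(0)|^2\mu$ is the law of $\bar\psi+B_1$, so unitarity gives $U_a(0,\bar\psi)=0$. The backward heat equation gives
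$$(\partial_s+\partial\cdot\bar\partial)U_a=-\sum_{b+c=a}\partial U_b\cdot\bar\partial U_c.\tag{12}$$

Put $u^\zeta=\sum_{a\le n_0}\zeta^a\bar\partial U_a$ and $p=\lceil L^4\rceil$. Solve
$$Z_s=\bar\psi+B_s+\int_0^su^\zeta(s',Z_{s'})\,ds'$$
recursively as a formal series in $\zeta$. Let $Y^\zeta$ be its truncation at degree $p$. It is an adapted process. We omit the superscript when $\zeta=1$.

**Lemma 8.** *Let $1\le a\le n_0$ and $1\le j\le3$. Let $P$ be the coefficient of $\zeta^b$ in $\zeta^a\partial^jU_a(s,Y_s^\zeta)$. Then $\|P\|_{L^{2p}}\le N^24^{-b}$.*

*Proof.* A connected diagram with $a$ edges has at most $a+1$ particles. So $P=0$ unless $a\le b\le3n_0p$, and we may assume $n:=2pb\le L^{11}$.

Expand $\mathbb E|P|^{2p}$ multilinearly. Start with $2p$ ordered *root* diagrams. Substitute the recursion for $Y^\zeta$ until only $\bar\psi$, $B$ and their conjugates remain. Then apply Wick's rule.

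Each term equals $A_t(G)$ for a diagram with $n$ edges and at most $2p$ components. It is multiplied by the weights of its constituent diagrams and by a number in $[0,1]$. That number is an integral, over a subset of a unit cube, of factors $1-s'$ and $\min(s',s'')$.

Every mixed particle of $G$ has exactly one of four origins:

1. it was already mixed in a constituent diagram;
2. it comes from substituting the drift or its conjugate;
3. it comes from a Wick contraction of $B$;
4. it comes from an index contraction in $|P|^2$.

The product of the constituent weights is $w(G)$ times the number of ways to distribute the edge labels among the constituents. Once the labels are distributed, the term is determined by $G$, the origins, the ordered list of roots, and the order of the indices in the $p$ norm contractions. Indeed, joins of type 1 recover the constituents, and joins of type 2 recover the substitutions.

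There are at most $n$ mixed particles. So $A_t(G)$ has total coefficient at most $4^nn^{2p}6^pw(G)$.

By Proposition 2, summed over the sizes of the components, $\sum w(G)|A_t(G)|\le N^{2p}2^n64^{-n}$. Hence
$$\|P\|_{L^{2p}}\le6pb\,N\,8^{-b}\le N^24^{-b}.\qquad∎$$

For a continuous path $Z$ define
$$\mathcal B(Z)=N^{-6}\sum_{a=1}^{n_0}\sum_{j=1}^34^a\Big(\int_0^1|\partial^jU_a(s,Z_s)|^2ds+|\partial^jU_a(1,Z_1)|^2\Big).$$
Lemma 8 gives $\|\mathcal B(Y)\|_{L^p}\le CN^{-2}$. Hence $\mathbb P(\mathcal B(Y)>1)\le N^{-p}$.

The drift of $Y$ is the part of $u^\zeta(s,Y_s^\zeta)$ of degree at most $p$. By Lemma 8, it differs from $u(s,Y_s)$ by at most $N^C4^{-p}$ in $L^2$.

Let $\mathbb W$ be the law of $\bar\psi+B$. Let $\tilde u$ equal $u(s,Z_s)$ until $\int|u|^2$ reaches $N^8$, and zero afterwards. On $\{\mathcal B\le2\}$ this stopping does not occur. Define a probability measure $\mathbb Q$ by
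$$\frac{d\mathbb Q}{d\mathbb W}=\exp\Big(2\operatorname{Re}\int\overline{\tilde u}\cdot dZ-\int|\tilde u|^2ds\Big).$$

We use Föllmer's entropy inequality [11]. In our normalization it states that if $dY=dB+\mathsf b\,ds$ with $\mathsf b$ adapted, then
$$\operatorname{Ent}(\operatorname{Law}Y\,|\,\mathbb W)\le\mathbb E\int|\mathsf b|^2ds.$$
Subtract $\mathbb E\log\frac{d\mathbb Q}{d\mathbb W}(Y)$ and use the bounds above. This gives
$$\operatorname{Ent}(\operatorname{Law}Y\,|\,\mathbb Q)\le\mathbb E\int|\mathsf b-\tilde u(Y)|^2ds\le N^C4^{-p}.$$
By Pinsker's inequality,
$$\|\operatorname{Law}Y-\mathbb Q\|_{TV}+\mathbb Q(\mathcal B>1)\le N^C2^{-p}.\tag{13}$$

### 4.3 The cutoff

Write $Z_s=\bar\psi+s(z-\bar\psi)+\beta_s$, where $\beta$ is an independent Brownian bridge. Under $|\Psi(0)|^2d\mu\,d\beta$, this path has law $\mathbb W$. From now on norms are taken in $L^2(d\mu\,d\beta)$, and derivatives are taken at fixed $\beta$.

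Let $\chi=\varphi(\mathcal B(Z))$. Here $\varphi$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

On $\{\mathcal B\le2\}$, Itô's formula and (12) give
$$\sum_{a\le n_0}U_a(1,Z_1)=\log\frac{d\mathbb Q}{d\mathbb W}+\int_0^1\sum_{b,c\le n_0<b+c}\partial U_b\cdot\bar\partial U_c\,ds.$$
The last integral is at most $N^C2^{-n_0}$ in modulus. Also $\partial^jS_a=\partial^jU_a(1,\cdot)$. So on $\{\mathcal B\le2\}$,
$$|\Phi|^2d\mu\,d\beta=(1+O(N^C2^{-n_0}))\,d\mathbb Q,\qquad|R|\le N^C2^{-n_0},\qquad|\partial^j\Phi|\le N^C|\Phi|\quad(j\le3).\tag{14}$$

We claim that
$$\|\dot\chi\,\Phi\|+\sum_{j=1}^3\|(\partial^j\chi)\Phi\|\quad\text{is negligible.}\tag{15}$$

Consider a derivative of a term $G(z)$ of some $U_a$, of order at most six in $z,\bar z$ and at most one in $t$. It is a sum of at most $n_0^C$ contractions of one holomorphic and one antiholomorphic tensor-valued polynomial. These are homogeneous of degree at most $n_0+1$, with coefficient tensors of norm at most $N^{Cn_0}$. There are at most $N^{Cn_0}$ diagrams.

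For a coefficient tensor $\mathcal T$, orthogonality of holomorphic monomials gives
$$\mathbb E|\mathcal T\cdot B_s^{\otimes i}|^{2q}\le(qi)!\,|\mathcal T|^{2q}.$$
Under $\mathbb Q$, the path $Z$ is a Brownian motion plus a vector of norm at most $2N^4$. Expand binomially in this vector and use Cauchy–Schwarz. It follows that the derivatives of $\chi$ in (15) have $L^4(\mathbb Q)$ norm at most $N^{Cn_0}\le e^{CL^3}$.

These derivatives vanish outside $\{1<\mathcal B<2\}$. By (13), that set has $\mathbb Q$-probability at most $e^{-cL^4}$. Hölder's inequality and (14) prove (15).

Now use (10) and integrate by parts in $z$:
$$\frac d{dt}\langle\Psi,\chi\Phi\rangle=\frac i2\langle\partial^2\Psi,V\partial^2(\chi\Phi)\rangle-\frac i2\langle\partial^2(\chi\Psi),V(\partial^2\Phi-R\Phi)\rangle+\langle\Psi,\dot\chi\,\Phi\rangle.$$
These steps are justified by (14), (15), and the fact that all polynomial multiples of derivatives of $\Psi$ lie in $L^2(\mu)$.

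The two terms that contain neither $R$ nor a derivative of $\chi$ cancel. The other terms are negligible by (14) and (15).

At $t=0$ we have $\chi\Phi=\Psi$. Moreover $t\le\tau\le N$, and by (14) the norm $\|\chi\Phi\|$ exceeds $1$ at most negligibly. Hence
$$\|\Psi-\chi\Phi\|\quad\text{is negligible.}\tag{16}$$

### 4.4 Observables

The operators $\partial_\alpha,\partial_\alpha^*$ satisfy the canonical commutation relations. Hölder's inequality in the spectral resolution of $\partial^*\partial$ gives, for $j\le2$,
$$\|\partial^jh\|\le C\|h\|^{1/3}(\|h\|+\|\partial^3h\|)^{2/3}.$$
By (14)–(16), $\|\partial^j\Psi-\chi\,\partial^j\Phi\|$ is therefore negligible.

Define the polynomial
$$P_{\mathcal O}(z)=\langle\Phi^{-1}\partial^j\Phi,\ \mathcal O\,\Phi^{-1}\partial^j\Phi\rangle_{\mathfrak h^{\otimes j}}.$$
We have $|\chi^2P_{\mathcal O}|\le N^C$. By (13), (14) and Lemma 8, up to negligible errors,
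$$\mathcal E_t(\mathcal O)=\mathbb E_{\mathbb Q}[\chi^2P_{\mathcal O}(Z_1)]=\mathbb E\,P_{\mathcal O}(Y_1).$$

Restore $\zeta$. Each term of $P_{\mathcal O}^\zeta$ contains at most four factors $\partial S_a$ or $\partial^2S_a$. By Lemma 8, the coefficient of $\zeta^b$ in $\mathbb E\,P^\zeta_{\mathcal O}(Y_1^\zeta)$ is at most $N^C3^{-b}$. So the degrees above $n_0$ are negligible.

To identify the other coefficients, work modulo $\zeta^{n_0+1}$. Put $U=\sum\zeta^aU_a$ and
$$\Theta(s,z)=e^{-U(s,z)}\,\mathbb E\big[(P^\zeta_{\mathcal O}\,e^{U(1,\cdot)})(z+B_{1-s})\big].$$
Both $e^U$ and $e^U\Theta$ solve the backward heat equation. Hence
$$(\partial_s+\partial\cdot\bar\partial+\bar\partial U\cdot\partial+\partial U\cdot\bar\partial)\Theta=0.$$
Apply Itô's formula coefficient by coefficient. It gives $\mathbb E\,P^\zeta_{\mathcal O}(Y_1^\zeta)=\Theta(0,\bar\psi)$. Since $U(0,\bar\psi)=0$, the right side is the Taylor series of $\langle\partial^j\Psi,\mathcal O\,\partial^j\Psi\rangle$. This proves Proposition 3. ∎

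## 5. Proof of Theorem 1

From now on $t\in[0,T]$ is the macroscopic time.

### 5.1 The limit series

Put $\alpha=\frac12k\cdot(\xi-t\eta)$ and define
$$\begin{aligned}\mathcal Q_t(F,F')(\eta,\xi)=-\frac{4g^2}{(2\pi)^6}\int d\eta'\,dk\int_0^\infty ds\ &|\hat\phi(k)|^2\sin\alpha\,\sin(\alpha+s|k|^2)\\&\times F(\eta-\eta',\xi+sk-t\eta')\,F'(\eta',t\eta'-sk).\end{aligned}$$

For every unit cube $\Delta\subset\mathbb R^6$,
$$\int_0^Tdt\int|\hat\phi(k)|\,\mathbf 1_\Delta(\eta',t\eta'-sk)\,ds\,dk\,d\eta'\le CT_*.\tag{17}$$
Indeed, the $(t,s)$ integral is at most $C\min(T/|k|,\,1/|k\times\eta'|)$. The $k$ integral then gives $C\min(T,1/|\eta'|)$, and $\eta'$ ranges over a unit cube.

On continuous functions use the norm $\|F\|=\sum_\Delta\sup_{[0,T]\times\Delta}|F|$, summed over the lattice unit cubes. By (17) and the discrete Young inequality,
$$\Big\|\int_0^t\mathcal Q_{t'}(F,F')\,dt'\Big\|\le Cg^2T_*\|F\|\,\|F'\|.$$
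For small $c_*$, the Duhamel series therefore converges to a solution of
$$F(t)=\hat f_0+\int_0^t\mathcal Q_{t'}(F(t'),F(t'))\,dt'.\tag{18}$$
Define $\hat f(t,\eta,\xi)=F(t,\eta,\xi+t\eta)$.

### 5.2 Doubled trees

Fix a doubled tree rooted at its mark, and sum over the signs of its edges. The result is the nested commutator of the operators $iV_e(t_e)$ with the observable, taken from the latest time to the earliest.

Parametrize each double edge by $(t',s,k,\eta')$ with $s>0$. Its microscopic times are $t'/\varepsilon+s$ and $t'/\varepsilon$. At these times the parent receives the momenta $k$ and $-k-\varepsilon\eta'$. The scale factor is $N\lambda^2\varepsilon^3\varepsilon^{-1}=g^2$.

By (2), these two commutators, taken consecutively, send $W_i(\varepsilon\eta,\xi)$ to
$$W_i(\varepsilon(\eta-\eta'),\,\xi+sk-t'\eta')\;W_j(\varepsilon\eta',\,t'\eta'-sk)$$
multiplied by
$$-4\sin\big(\tfrac12k\cdot(\xi-t'\eta-\varepsilon s\eta)\big)\,\sin\big(\tfrac12(k+\varepsilon\eta')\cdot(\xi-t'\eta+2sk)\big).$$
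As $\varepsilon\to0$, this gives the kernel of $\mathcal Q_{t'}$.

By (5), the whole integrand is dominated by a product of factors $|\hat\phi(k)|$ and fixed rapidly decreasing functions of the arguments of $\hat f_{0,N}$. These arguments do not depend on $\varepsilon$. The majorant is integrable by (17), applied from the root outwards.

For almost every value of the variables, the two edges of each double edge are consecutive in time once $\varepsilon$ is small. The nested commutator then vanishes unless each double edge is earlier than the one above it. By dominated convergence, the doubled trees with $a$ double edges, divided by $N$, converge in sum to the $a$-th term of the Duhamel series of (18).

The same argument applies along any sequence $t_N\to t$. Take $O=W(\varepsilon\eta,\xi+t\eta)$, which is the Weyl observable in the interaction picture. Propositions 2 and 3 give, uniformly in $t$,
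$$N^{-1}\mathcal E_{t/\varepsilon}(O)\to\hat f(t,\eta,\xi).\tag{19}$$

### 5.3 Fixed particle number and chaos

Write $\mathcal E=\mathcal E_{t/\varepsilon}$. Since $O$ is unitary,
$$\Big\|\Big(\sum_iO_i-\mathcal E(O)\Big)\Psi\Big\|^2=N+\mathcal E(O^*\otimes O)-|\mathcal E(O)|^2\le CN.$$
For the inequality use Propositions 2 and 3. The diagrams whose two marks lie in different components cancel $|\mathcal E(O)|^2$ up to a negligible error. The connected diagrams contribute $O(N)$.

The $N$-particle sector has weight $e^{-N}N^N/N!\ge cN^{-1/2}$. Its normalized vector $\Psi_N$ therefore satisfies
$$\Big\|\frac1N\Big(\sum_iO_i-\mathcal E(O)\Big)\Psi_N\Big\|^2\le CN^{-1/2}.$$

Apply this to $k$ Weyl operators $O^1,\dots,O^k$. The averages $N^{-1}\sum_iO_i^l$ have norm at most one. So the expectation of their product converges to the product of the limits (19). By permutation symmetry, that expectation equals $\hat f_N^{(k)}+O(k^2/N)$. Since $|\hat f_N^{(k)}|\le1$, this proves the convergence in part 2.

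### 5.4 Identification of the equation

The function $e^{-\varepsilon(|\eta|^2+|\xi|^2)/4}\hat f_N^{(1)}$ is the characteristic function of the Husimi probability measure. By Lévy's theorem, $f(t)$ is a probability measure. Since $\|F\|<\infty$, it has a continuous density, and $\int f\,dv$ is bounded uniformly in $t$ and $y$.

Insert $e^{-\theta s}$ in $\mathcal Q_t$ and write $\xi'=\xi-t\eta$. Expand the sines, change $k$ to $-k$ in half of the terms, and use the convolution theorem in $\eta'$. The result is
$$\frac{g^2}{(2\pi)^3}\int e^{i(\eta\cdot y+\xi'\cdot v)}\,(e^{i\xi'\cdot k}-1)\,\frac{2\theta\,|\hat\phi(k)|^2}{\theta^2+(|k|^2+k\cdot(v-u))^2}\,f(y,v)f(y,u)\,dk\,du\,dv\,dy.$$

The image of $|\hat\phi|^2dk$ under $k\mapsto|k|^2+k\cdot(v-u)$ has a continuous density, bounded uniformly in $v-u$. Indeed, the density is the integral of $|\hat\phi|^2$ over a sphere, divided by the diameter of that sphere. So we may let $\theta\to0$, and the Lorentzian becomes $2\pi\delta(|k|^2+k\cdot(v-u))$.

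Put $k=a\omega$ with $a\in\mathbb R$, so that $dk=\frac12a^2\,da\,d\omega$. The limit is then $\widehat{Q(f,f)}(\eta,\xi')$, with exactly the constant $g^2/(8\pi^2)$. Thus (18) is the mild form of (1).

The collision kernel is bounded, so
$$\|Q(f,h)\|_{L^1}\le Cg^2\int\|f(y,\cdot)\|_{L^1_v}\|h(y,\cdot)\|_{L^1_v}\,dy.$$
This gives $f\in C([0,T];L^1)$. With Gronwall's inequality it also gives uniqueness in the stated class. Theorem 1 is proved. ∎

## References

1. X. Chen, J. Holmer, *The derivation of the Boltzmann equation from quantum many-body dynamics*, arXiv:2312.08239.
2. X. Chen, Y. Guo, *On the weak coupling limit of quantum many-body dynamics and the quantum Boltzmann equation*, Kinet. Relat. Models 8 (2015), 443–465.
3. D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, *Some considerations on the derivation of the nonlinear quantum Boltzmann equation*, J. Stat. Phys. 116 (2004), 381–410.
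4. D. Benedetto, F. Castella, R. Esposito, M. Pulvirenti, *From the N-body Schrödinger equation to the quantum Boltzmann equation: a term-by-term convergence result in the weak coupling regime*, Commun. Math. Phys. 277 (2008), 1–44.
5. L. Erdős, M. Salmhofer, H.-T. Yau, *On the quantum Boltzmann equation*, J. Stat. Phys. 116 (2004), 367–380.
6. P. S. Madsen, P. T. Nam, H. Spohn, M.-B. Tran, *On the asymptotic behavior at the kinetic time of a weakly interacting Fermi gas*, arXiv:2605.13499.
7. J. Lukkarinen, H. Spohn, *Weakly nonlinear Schrödinger equation with random initial data*, Invent. Math. 183 (2011), 79–188.
8. T. Chen, M. Hott, *On the emergence of quantum Boltzmann fluctuation dynamics near a Bose–Einstein condensate*, J. Stat. Phys. 190 (2023), 85.
9. J. Lukkarinen, S. Pirnes, *Symmetric and antisymmetric cumulant hierarchies and Wick polynomials of operators*, arXiv:2610.31374.
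10. Y. Deng, Z. Hani, *Full derivation of the wave kinetic equation*, Invent. Math. 233 (2023).
11. J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. Henri Poincaré Probab. Stat. 49 (2013), 885–899.
12. R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, Probab. Surv. 21 (2024).
13. W. Mader, *Homomorphieeigenschaften und mittlere Kantendichte von Graphen*, Math. Ann. 174 (1967), 265–268.
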